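# Quasi-periodic motions of the Fermi–Pasta–Ulam–Tsingou chain in the thermodynamic limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Fermi–Pasta–Ulam–Tsingou chain of $N$ particles has invariant tori of any prescribed dimension $b$, below a threshold in the *energy per particle that does not depend on $N$*. The tori exist for most choices of $b$ normal modes and of their amplitudes, and almost all the energy stays in these modes for all time. For $N=\infty$ they are infinite energy solutions, quasi-periodic in space and in time. The proof carries W.-M. Wang's method for space quasi-periodic Schrödinger equations to a setting where the wave numbers are not continuous parameters.

*Keywords:* FPUT problem, $q$-tori, multi-phase waves, small divisors, Cartan estimate, semi-algebraic geometry.

**Contents**

1. Introduction to the Theorem
2. Green's function estimates along lines
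3. Nonlinear analysis – proof of the Theorem

## 1. Introduction to the Theorem

The Fermi–Pasta–Ulam–Tsingou (FPUT) chain is the system
$$\ddot q_x=\mathcal U'(q_{x+1}-q_x)-\mathcal U'(q_x-q_{x-1}).\tag{1.1}$$
Here $x\in\mathbb Z/N\mathbb Z$, or $x\in\mathbb Z$, in which case we write $N=\infty$. The potential is real analytic near $0$, and
$$\mathcal U(r)=\tfrac12r^2+\tfrac\alpha3r^3+\tfrac\beta4r^4+O(r^5),\qquad(\alpha,\beta)\neq(0,0).$$
The linear waves have wave numbers in $\mathbb K_N=\frac{2\pi}N\mathbb Z$, with $\mathbb K_\infty=\mathbb R$, and dispersion relation $\Omega(\phi)=2\sin(\phi/2)$.

We ask whether quasi-periodic motions survive when $N\to\infty$ at fixed energy per particle. We look for them in the form
$$q_x(t)=U(\vartheta+xk-t\omega),\qquad U:\mathbb T^b\to\mathbb R,\quad\vartheta\in\mathbb T^b.\tag{A}$$
The parameters are the wave numbers $k\in(\mathbb K_N\cap(0,2\pi))^b$ and the amplitudes $a\in[1,2]^b$. Let $\mathbb P$ be the uniform probability on the pairs $(k,a)$. Define the $b\times b$ matrix $\Gamma=\Gamma(k)$ and the frequencies $\omega$ by
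$$\Gamma_{jj}=3\beta+2\alpha^2\cot^2\tfrac{k_j}2,\qquad\Gamma_{jl}=6\beta-4\alpha^2\quad(j\neq l),\tag{1.2}$$
$$\omega_j=\Omega(k_j)\Big(1+\epsilon^2\sum_l\Gamma_{jl}a_l^2\Big)^{1/2}.\tag{1.3}$$

**Theorem.** *Let $b\ge2$ and $\sigma>0$. There are $\epsilon_0>0$ and $C$, depending only on $b,\sigma,\mathcal U$, with the following property. For*
$$0<\epsilon<\epsilon_0,\qquad1/\epsilon\le N\le\infty,$$
*there is a Borel set $\mathcal G$ with $\mathbb P(\mathcal G)\ge1-\sigma$ such that, for each $(k,a)\in\mathcal G$, equation (1.1) has solutions (A) for all $\vartheta$, with $\omega$ given by (1.3) and*
$$U(\vartheta)=2\epsilon\sum_{j=1}^b\frac{a_j}{\Omega(k_j)}\sin\vartheta_j+\sum_{n\in\mathbb Z^b}c_ne^{in\cdot\vartheta},\qquad\sum_n|c_n|e^{|n|}\le C\epsilon^2.\tag{1.4}$$
*The $\omega_j$ are rationally independent, the $\pm k_j$ are distinct modulo $2\pi$, and $\Omega(k_j)\ge1/C$. If $N=\infty$, then $k_1,\dots,k_b,2\pi$ are also rationally independent.*

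**Corollary.** *Let $N<\infty$. For $\epsilon_0$ small, these solutions fill an analytic embedded invariant $b$-torus, with energy per particle $2\epsilon^2\sum_ja_j^2+O(\epsilon^3)$. At all times, the normal modes other than $\pm k_1,\dots,\pm k_b$ carry a fraction $O(\epsilon^2)$ of the harmonic energy. The constants are independent of $N$.*

*Proof.* At $t=0$, (1.4) gives
$$N^{-1}\sum_xq_xe^{-ik_jx}=-i\epsilon a_j\Omega(k_j)^{-1}e^{i\vartheta_j}+O(\epsilon^2)\quad\text{in }C^1(\mathbb T^b).$$
So the torus is embedded. The second sum in (1.4) contributes $O(\epsilon^2)$ to $\dot q_x$ and to $q_{x+1}-q_x$, uniformly in $x$ and $t$. Parseval's identity gives the rest. $\square$

### 1.1 Some background

Fermi, Pasta, Ulam and Tsingou [FPU] observed that energy placed in a few modes did not spread to the others. Invariant tori are the classical explanation. Whether it survives the thermodynamic limit is a long-standing question, see [G].

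For *fixed* $N$, the hypotheses of the KAM theorem were verified by Rink [R1, R2] and by Henrici and Kappeler [HK]. The resulting threshold depends on $N$. The metastability theorems of [BP, BM] hold for energy per particle $O(N^{-4})$, and for finite times. At fixed energy per particle there are adiabatic invariants [GMMP], again for finite times.

Tori that continue finitely many modes are called $q$-tori. They were introduced in [CEB], following the periodic $q$-breathers of [FIK], and studied by formal series and numerically. Some exact solutions are known for all $N$:

- the wave trains, which are the case $b=1$ [FV, I];
- the finite gap solutions of the integrable Toda chain;
- periodic repetitions of the solutions of a chain with $P$ particles. These require $P\mid N$ and $k\in\mathbb K_P^b$.

On the infinite chain, multi-phase waves with one basic time frequency were constructed in [DKV]. The KAM tori for infinite systems in [FSW] and [DFP] have decaying actions.

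To our knowledge, the Theorem is the first to give tori of dimension $b\ge2$ for a non-integrable FPUT chain, on typical modes, with a threshold uniform in $N$.

### 1.2 About the Theorem

The result covers the $\alpha$-model, the $\beta$-model and the Lennard-Jones chain. There is no external parameter, and no arithmetic condition on $N$.

The tori are lower dimensional, and $\epsilon_0$ depends on $b$. We make no claim about their stability, about tori of maximal dimension, or about chains with fixed ends.

The difficulty is that the gaps between the normal frequencies are $O(1/N)$, while the nonlinearity has fixed size and does not decay in space. So there is no spectral gap to perturb about.

### 1.3 The method

The key idea is taken from Wang [W], who met the same difficulty for the nonlinear Schrödinger equation on $\mathbb R$. One expands in a space-time quasi-periodic Fourier series and treats the *space frequencies as parameters*. The linearized operator is then quasi-periodic, with a two-dimensional phase $(\theta,\phi)$, and semi-algebraic geometry controls its resonances.

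The nonlinear scheme goes back to [CW] and [B1]. The matrix Cartan estimate is from [BGS, B1], and the elimination of phases by resonances at separated scales is from [B2].

For finite $N$ the wave numbers lie on a grid, and this calls for two additions.

- *Two kinds of stages.* At early stages the grid is finer than the resonances, and $k$ behaves as a continuous parameter. At late stages $\phi$ takes so few values that we can sum over them. We choose the scales so that no stage falls in between.
- *Estimates along lines.* Invertibility at a given Fourier site is needed at every distance from the origin, including distances comparable to $N$. We obtain it with $k$ fixed, by proving the large deviation estimate along slanted lines in $(\theta,\omega)$.

*Organization of the paper.* Sect. 2 contains the linear analysis. Sect. 3 solves the nonlinear equation.

Throughout, $\epsilon$ is small. The constants $C,c>0$ depend only on $b,\sigma,\mathcal U$. They never depend on $N$, on $\epsilon$, or on the stage of the induction.

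## 2. Green's function estimates along lines

### 2.1 The equation in Fourier space

Let $|n|$ be the sup norm, $\Lambda_M=\{n\in\mathbb Z^b:|n|\le M\}$, and $e_j$ the basis vectors. For $1\le\gamma\le2$, and for sequences $f$ and matrices $Y$, set
$$\|f\|_\gamma=\sum_n|f(n)|e^{\gamma|n|},\qquad\|Y\|_\gamma=\sup_n\sum_m|Y(m,n)|e^{\gamma|m-n|}.$$
Products of sequences are convolutions. Both norms are submultiplicative, and $\|Yf\|_\gamma\le\|Y\|_\gamma\|f\|_\gamma$. Write
$$z=(\omega,k),\qquad nz=(n\cdot\omega,n\cdot k),\qquad d(\theta,\phi)=\theta^2-\Omega(\phi)^2,$$
$$g(r)=\epsilon^{-1}\mathcal U'(\epsilon r)-r=\epsilon\alpha r^2+\epsilon^2\beta r^3+\cdots.$$
Let $\mathcal E$ be the space of even sequences vanishing at $0$. For $v\in\mathcal E$, put $r(n)=\Omega(n\cdot k)^2v(n)$ and
$$F(v)(n)=d(nz)v(n)-g(r)(n)\quad(n\neq0),\qquad F(v)(0)=0.\tag{2.1}$$

Suppose that $v$ is real and exponentially decaying, and that $F(v)=0$. Let $\tilde v,\tilde r$ be the functions on $\mathbb T^b$ with Fourier coefficients $v,r$. Then $(\omega\cdot\partial)^2\tilde v+\tilde r+g(\tilde r)$ is constant. The function
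$$U(\vartheta)=\epsilon\big[\tilde v(\vartheta-k/2)-\tilde v(\vartheta+k/2)\big]\tag{2.2}$$
satisfies $U(\vartheta+k/2)-U(\vartheta-k/2)=\epsilon\tilde r(\vartheta)$. Hence (A) solves (1.1). It is $N$-periodic in $x$ if $k\in\mathbb K_N^b$.

### 2.2 The linearized operator and its columns

For a phase $\xi=(\theta,\phi)$ and a sequence $V$, define $T=T(\xi;z,V)$ by
$$T\delta_n=d(\xi+nz)\,\delta_n-\Omega(\phi+n\cdot k)^2\,V(\cdot-n).\tag{2.3}$$
Translation by $n$ conjugates $T(\xi)$ to $T(\xi+nz)$. The derivative $F'(v)$ is $T(0;z,g'(r))$, with the row $n=0$ deleted.

We work with single approximate columns of the Green's function $T^{-1}$.

**Definition.** An *$s$-column*, in the norm $\gamma$, is a real sequence $w$ supported in $\Lambda_s$ with $\|w\|_\gamma\le e^s$. Its *defect* is $\|Tw-\delta_0\|_\gamma$.

By covariance, a column for the phase $\xi+nz$, translated by $n$, is an approximate column of $T(\xi)^{-1}$ at the site $n$.

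Two facts follow directly from (2.3). In both, $(\xi,z)$ is real, $z$ is bounded and $\|V\|_\gamma\le C\epsilon$. We perturb $(\xi,z,V)$ by a complex amount of size $\Delta$, measuring $V$ in $\|\cdot\|_\gamma$.

**(C1)** If $|\theta|\le4$, $s$ is large and $\Delta\le e^{-2s}$, the defect of an $s$-column changes by at most $e^{2s}\Delta$.

**(C2)** If $|\theta|>3$ and $\Delta\le1$, the *trivial column* $\delta_0/d(\xi)$ has defect at most $C(\epsilon+\Delta)$.

### 2.3 A Cartan estimate

We use Cartan's estimate in the following form [L, Lecture 11]. Let $f$ be holomorphic on $|\zeta|\le2eR$, with $|f(0)|=1$ and $|f|\le e^K$. Then for $H$ large, $\log|f|\ge-HK$ on $|\zeta|\le R$, outside discs whose radii sum to at most $CRe^{-H}$.

**Lemma A.** *Let $M$ be large, $\ell=M^{1/(8b)}$, and $1\le\gamma'<\gamma\le2$ with $\gamma-\gamma'\ge M^{-1/4}$. For $n\in\Lambda_M$, let $w_n$ be an $\ell$-column in the norm $\gamma$, translated by $n$. Let $T(\zeta)$, $|\zeta|\le\varrho$, be a holomorphic family of operators (2.3), real for real $\zeta$. Assume that the matrix $Y(\zeta)$ with columns $T(\zeta)w_n$ satisfies $\|Y\|_\gamma\le e^{2\ell}$.*

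*Let $\mathcal B\subset\Lambda_M$ have diameter at most $\ell$. Assume that*
$$\sum_m|(T(\zeta)w_n-\delta_n)(m)|\,e^{\gamma|m-n|}\le\tfrac12\tag{2.4}$$
*holds for all $\zeta$ if $n\notin\mathcal B$, and at one common point $\zeta_*$, with $|\zeta_*|\le\varrho/100$, if $n\in\mathcal B$.*

*Then for real $|\zeta|\le\varrho/100$, outside a set of measure $\varrho\exp(-M^{1/5})$, there is a $2M$-column whose defect for $T(\zeta)$, in the norm $\gamma'$, is at most $e^{-\sqrt M}$.*

*Proof.* Let $\hat Y$ be the square matrix formed by the rows of $Y$ in $\Lambda_M$. Put $\mathcal R=\Lambda_M\setminus\mathcal B$ and $m=\#\mathcal B$, so that $m\ell\le CM^{1/4}$. By (2.4), $\|Y_{\mathcal{RR}}^{-1}\|_\gamma\le2$ and $\|Y_{\mathcal{BR}}\|_\gamma\le\frac12$ on the whole disc. So the Schur complement
$$\mathcal S=Y_{\mathcal{BB}}-Y_{\mathcal{BR}}Y_{\mathcal{RR}}^{-1}Y_{\mathcal{RB}}$$
is holomorphic, with $\|\mathcal S\|_\gamma\le2e^{2\ell}$ and $|\det\mathcal S|\le(2e^{2\ell})^m$.

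At $\zeta_*$ we have $\|\hat Y^{-1}\|_\gamma\le2$. Since $\mathcal S^{-1}$ is a block of $\hat Y^{-1}$, this gives $|\det\mathcal S(\zeta_*)|\ge2^{-m}$. Apply Cartan's estimate about $\zeta_*$, with $R=\varrho/50$, $K=CM^{1/4}$ and $H=cM^{1/4}$. Outside a set of the stated measure, $|\det\mathcal S|\ge e^{-\sqrt M}$.

Cramer's rule and $\operatorname{diam}\mathcal B\le\ell$ now give $\|\mathcal S^{-1}\|_\gamma\le e^{2\sqrt M}$. Hence $\|\hat Y^{-1}\|_\gamma\le e^{3\sqrt M}$.

Let $y=\hat Y^{-1}\delta_0$ and $w=\sum_ny(n)w_n$. Then $w$ is a $2M$-column. The sequence $Tw-\delta_0$ vanishes on $\Lambda_M$, and its $\gamma$-norm is at most $e^{4\sqrt M}$. So its $\gamma'$-norm is at most $\exp(4\sqrt M-M^{3/4})$. $\square$

### 2.4 The initial conditions on $k$, and the scales

Write $\Omega(k)=(\Omega(k_j))_{j\le b}$.

**Lemma 2.1.** *There is $c_0=c_0(b)\in(0,\frac1{100})$ such that, with $L_0=\epsilon^{-c_0}$, the following hold for all $k$ outside a set of probability $\epsilon^{c_0}$.*

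(a) *$|d(n\cdot\Omega(k),n\cdot k)|\ge\epsilon^{1/10}$ for $n\in\Lambda_{L_0}\setminus\{0,\pm e_j\}$.*

(b) *For all real $\xi$ and $z$ with $|z-(\Omega(k),k)|\le\epsilon$, the set*
$$\{n\in\Lambda_{L_0/2}:|d(\xi+nz)|\le\epsilon^{1/2}\}$$
*has at most two elements, or has diameter at most $2$.*

*Proof.* We regard all functions as trigonometric polynomials in $\kappa=k/2$. The function in (a) is $(2\sum_jn_j\sin\kappa_j)^2-2+2\cos(2n\cdot\kappa)$. Its coefficient at the frequency $2n$ equals $1$.

Suppose that (b) fails. After a translation, the set contains three distinct sites $0,n,n'$ with diameter at least $3$. Put $u=n\cdot\Omega(k)$ and $u'=n'\cdot\Omega(k)$. There are then $\psi\in\mathbb R$, $y\in n\cdot\kappa+\{0,\pi\}$ and $y'\in n'\cdot\kappa+\{0,\pi\}$ such that
$$u=2\sin(\psi+y)-2\sin\psi+O(\epsilon^{1/4})=4\sin\tfrac y2\cos(\psi+\tfrac y2)+O(\epsilon^{1/4}),$$
and likewise for $u',y'$. Eliminate $\psi$ using the identity
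$$\cos^2p+\cos^2p'-2\cos p\cos p'\cos(p-p')=\sin^2(p-p').$$
We obtain $P=O(\epsilon^{1/4})$, where
$$\begin{aligned}P={}&u^2\sin^2\tfrac{y'}2+u'^2\sin^2\tfrac y2-\tfrac12uu'\big(1+\cos(y-y')-\cos y-\cos y'\big)\\&-2(1-\cos y)(1-\cos y')(1-\cos(y-y')).\end{aligned}$$

Choose a linear form $\lambda$, injective on $\mathbb Z^b$, with $|\lambda(e_j)|\le1$ and
$$R:=\max(|\lambda(n)|,|\lambda(n')|,|\lambda(n-n')|)>2.$$
A small perturbation of a suitable coordinate will do. On the frequencies of the first line of $P$ we have $\lambda\le R+2$. The top frequency of the second line has $\lambda=2R>R+2$, and its coefficient has modulus $1/4$.

So there are at most $CL_0^{2b}$ polynomials to consider. Each has at most $J=J(b)$ terms, and has a coefficient of modulus at least $1/4$.

Nazarov's theorem [N] states that a trigonometric polynomial $p$ in one variable, with $J$ terms, satisfies
$$\sum|\hat p|\le(C/|E|)^{J-1}\sup_E|p|$$
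for every $E\subset\mathbb T$ of positive measure. Apply it along the closed lines $\kappa+\mathbb R\mathbf m$, where $\mathbf m\in\mathbb Z^b$ separates the frequencies, and average over $\kappa$. Each of our polynomials then has modulus at least $2\epsilon^{1/10}$, outside a set of measure $C\epsilon^{1/(10J)}$.

Take $c_0=1/(100bJ)$, with $J\ge2$. The polynomials are $CL_0^3$-Lipschitz and $N\ge1/\epsilon$. So if one of them is smaller than $\epsilon^{1/10}$ at a point of $\mathbb K_N^b$, it is smaller than $2\epsilon^{1/10}$ on the grid cell of that point. The measure estimate therefore passes to $\mathbb P$. $\square$

**The scales.** Set
$$D=32b^2,\qquad\tau=\frac1{6D},\qquad A=\frac2\tau,\qquad\gamma_i=1+2^{-i},\qquad h_{i+1}=\exp(h_i^{\tau/2}).$$
Call stage $i\ge1$ *continuous* if $N\ge\exp(h_i^2)$, and *discrete* if $N\le\exp(h_i^{\tau/4})$. Stage $0$ is continuous by convention.

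We choose $h_1\in\{h_*,h_*^{4A}\}$, where $h_*=L_0^{1/A^6}$, so that *every stage is continuous or discrete*. This is possible. Merge the two candidate sequences in increasing order. Each term is at least the $4A$-th power of the preceding one, so at most one term $h$ satisfies $h^{\tau/4}<\log N<h^2$. We take a sequence that does not contain it.

Put $\mathbb F_i=\mathbb R$ at continuous stages and $\mathbb F_i=\mathbb K_N$ at discrete ones. Then $\mathbb K_N\subset\mathbb F_{i+1}\subset\mathbb F_i$.

Let $\rho_0$ be the largest power of $2$ below $\epsilon^2L_0^{-1/4}$, and let $L_0'=L_0$. For $i\ge1$, let $\rho_i$ be the largest power of $2$ below $\exp(-4h_i^A)$, and set
$$L_i'=e^{h_i},\qquad L_i=1/\rho_i,\qquad\Sigma_i=\{h_i,h_i^A,h_i^{A^2}\}.$$
For $i\ge1$ we shall use repeatedly that
$$\epsilon^{-1},\ 2^i,\ \rho_{i-1}^{-1}\le\exp\big((\log h_i)^C\big),\qquad h_{i+1}^{A^3}\le\exp(h_i^{3\tau/4}).\tag{2.5}$$

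### 2.5 The estimates at the initial stage

A *stage $i$ pair* $(Q,V)$ consists of the following.

- A half-open dyadic cube $Q\subset[0,7]^{2b}$ of side $\rho_i$. We write $\tilde Q$ for the concentric complex polydisc of radius $4\rho_i$.
- A holomorphic map $z\mapsto V(z)$ on $\tilde Q$, real for real $z$, with $\|V\|_{\gamma_i}\le C\epsilon$.

For such a pair, we call $\xi$ *$s$-regular at $z\in Q$* if some $s$-column has defect at most $s^{-2b}$ for $T(\xi;z,V(z))$, in the norm $\gamma_{i+1}$.

**Property LD.** A stage $i$ pair has Property LD if the following holds. Let $s\in\Sigma_{i+1}$ and $\phi\in\mathbb F_i$. Let $z(\theta)=(\omega+\theta\nu,k)$ be any real line with $|\nu|\le1/L_i$. Then
$$\operatorname{meas}\{\theta\in[-4,4]:z(\theta)\in Q,\ (\theta,\phi)\text{ is not $s$-regular at }z(\theta)\}\le e^{-s^\tau}.\tag{2.6}$$

To prove (2.6), we fix $\theta_0\in[-4,4]$ with $z(\theta_0)\in Q$, and set
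$$T(\zeta)=T\big((\theta_0+\zeta,\phi);\,z(\theta_0+\zeta),\,V(z(\theta_0+\zeta))\big).\tag{2.7}$$
*It suffices to verify the hypotheses of Lemma A*, with $\gamma=\gamma_i$, $\gamma'=\gamma_{i+1}$, some $M\in\{s^{1/D},s/2\}$, and a radius $\varrho\le1$ independent of $\theta_0$. Indeed, the resulting columns show $s$-regularity. Covering by $C/\varrho$ intervals then gives the bound $C\exp(-s^{1/(5D)})\le e^{-s^\tau}$.

**Lemma B.** *Let $(Q,V)$ be a stage $0$ pair. Assume that $Q$ contains a point $(\omega_*,k_*)$ such that $k_*$ satisfies Lemma 2.1(b), $\Omega(k_{*j})\ge c$ and $|\omega_*-\Omega(k_*)|\le C\epsilon^2$. Assume that the part of $V$ outside $\{\pm e_j\}$ has norm at most $C\epsilon^2$. Then $(Q,V)$ has Property LD.*

*Proof.* Take $\varrho=\epsilon^2L_0^{1/2}$. Since $\varrho/L_0\le\rho_0$, the family (2.7) is defined. Note that $s\le L_0^{1/10}$.

Let $(\theta_n(\zeta),\phi_n)$ be the phase at the site $n$, and let $d_n(\zeta)$ be the value of $d$ there. Put $\Omega_n=|\Omega(\phi_n)|$. For $|n|\le s$, the function $\theta_n$ is affine, with slope $1+n\cdot\nu\in[\frac12,2]$.

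Let $\mathcal B_M=\{n\in\Lambda_M:|d_n(0)|\le\epsilon^{1/2}\}$. If $\mathcal B_{s^{1/D}}$ has diameter at most $2$, take $M=s^{1/D}$. Otherwise Lemma 2.1(b) shows that $\mathcal B_{s/2}=\mathcal B_{s^{1/D}}$ consists of two points, and we take $M=s/2$. In both cases $\mathcal B=\mathcal B_M$ has diameter at most $\ell$, and $\#\mathcal B\le3^b$.

For $n\notin\mathcal B$, take $w_n=\delta_n/d_n(0)$. The left side of (2.4) is at most $C(M\varrho+\epsilon)\epsilon^{-1/2}\le\frac12$.

To treat $\mathcal B$, choose a real $\zeta_*$ with $|\zeta_*|\le\varrho/100$ and
$$\Delta_m:=\min_\pm|\theta_m(\zeta_*)\pm\Omega_m|\ge\epsilon^2L_0^{1/4}\qquad\text{for all }m\in\mathcal B+\Lambda_1.$$
This excludes a set of measure only $C\epsilon^2L_0^{1/4}\ll\varrho$. From now on we evaluate at $\zeta_*$. We have $|d_m|\ge\Delta_m\max(\Delta_m,\Omega_m)$.

Let $n\in\mathcal B$ and $m=n\pm e_j$. The numbers $\Omega_n,\Omega_m,\Omega(k_j)$ are the sides of the triangle with vertices $1,e^{i\phi_n},e^{i\phi_m}$. For a triangle inscribed in the unit circle, with sides $p_l$ and opposite angles $\alpha_l$,
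$$p_1+p_2-p_3=8\sin\tfrac{\alpha_1}2\sin\tfrac{\alpha_2}2\cos\tfrac{\alpha_3}2\ge\tfrac18p_1p_2p_3.$$
Since $|\theta_m-\theta_n|=\Omega(k_j)+O(\epsilon^2)$, it follows that $\Delta_n+\Delta_m\ge c\,\Omega_n\Omega_m-C\epsilon^2$. Hence $\max(\Delta_n,\Delta_m)\ge c\,\Omega_n\Omega_m$, and
$$|d_n|\ge\epsilon^2L_0^{1/4}\Omega_n,\qquad|d_nd_m|\ge c\,\epsilon^2L_0^{1/4}\,\Omega_n^2\Omega_m^2.\tag{2.8}$$

Now take
$$w_n=\frac1{d_n}\Big(\delta_n+\Omega_n^2\sum_{e=\pm e_j}\frac{V(e)}{d_{n+e}}\,\delta_{n+e}\Big).$$
In $Tw_n-\delta_n$, the terms that are linear in the $V(\pm e_j)$ cancel. By (2.8), the left side of (2.4) is at most
$$C\epsilon^2\Big(\frac{\Omega_n^2}{|d_n|}+\sum_e\frac{\Omega_n^2\Omega_{n+e}^2}{|d_nd_{n+e}|}\Big)\le CL_0^{-1/4}.$$
All the columns have norm at most $\epsilon^{-8}$, while $\ell\ge\epsilon^{-c}$. So Lemma A applies. $\square$

### 2.6 The Main Lemma

Let $\mathfrak m$ be the product of Lebesgue measure in $\omega$ with $N^{-b}$ times counting measure on $\mathbb K_N^b$. For $N=\infty$, let it be Lebesgue measure.

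**Main Lemma.** *Let $i\ge1$, and let $(Q,V)$ be a stage $i-1$ pair with Property LD. There is a Borel set $\mathcal Z\subset Q$ with*
$$\mathfrak m(\mathcal Z)\le h_{i+1}^{-1/(10bD)}$$
*and the following property. Let $(Q',V')$ be a stage $i$ pair such that $Q'\subset Q$ and*
$$\|V'-V\|_{\gamma_i}\le\exp(-h_i^{A^3})\quad\text{on }\tilde Q'.$$
*If $Q'$ contains a point $z_*=(\omega_*,k_*)\notin\mathcal Z$ with $k_*\in\mathbb K_N^b$, then $(Q',V')$ has Property LD.*

### 2.7 Semi-algebraic sets

A semi-algebraic set has degree at most $B\ge2$ if it is defined by $p$ polynomial sign conditions of degree at most $p'$, with $pp'\le B$. Such a set has at most $B^C$ components. A set obtained from it by a fixed first order formula, in a bounded number of variables, has degree at most $B^C$. See [BPR] and [B1, Chap. 9].

Let $Y$ be a planar set of degree $B$ in a fixed box, and let $0<\mu<1$. The boundary of $Y$ lies on an algebraic curve of degree at most $B$. Count the components of this curve and its crossings with the lines of a generic grid of mesh $\mu$. This shows that the boundary meets at most $B^C/\mu$ squares of the grid. Consequently:

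**(P1)** If $Y$ has area at most $C\mu$, it is covered by $B^C/\mu$ squares of side $\mu$.

**(P2)** If $Y$ contains no axis-parallel square of side $\mu$, its area is at most $B^C\mu$.

The next result is due to Bourgain: [B1, Lemma 9.9] and [B2, (1.5)]. It is also Lemma 2.2 of [W]. For the parametrization theorem behind it, see [BN].

**Lemma 2.2.** *Let $S\subset[0,1]^{n_1}\times[0,1]^{n_2}$ be semi-algebraic, of degree $B$ and measure less than $\mu$, with $\log B\ll\log(1/\mu)$. Let $\kappa>\mu^{1/(n_1+n_2)}$. Then $S=S_1\cup S_2$, where:*

- *the projection of $S_1$ to the first factor has measure less than $B^C\kappa$;*
- *$\operatorname{meas}_{n_2}(S_2\cap L)<B^C\kappa^{-1}\mu^{1/(n_1+n_2)}$ for every $n_2$-dimensional plane $L$ onto which each basis vector of the first factor projects with length less than $\kappa/100$.*

Let $\mathcal V=[-8,8]\times[0,2\pi]$. Let $\eta_n(z)$ be $nz$, with its second component reduced modulo $2\pi$. Over $Q$, the graph of $\eta_n$ consists of at most $C|n|$ affine pieces.

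**Lemma 2.3.** *Let $h=h_i$. Let $S\subset Q\times\mathcal V$ have degree at most $h^C$, and let all its sections $S_z$ have area at most $\exp(-h^\tau/5)$. For $1\le R\le\exp(h^{3\tau/4})$,*
$$\operatorname{meas}\{z\in Q:\eta_n(z)\in S_z\text{ for some }R\le|n|\le\exp(h^{3\tau/4})\}\le h^C/R.$$
*The same holds in the variable $\omega$ alone, with $k$ fixed, $[-8,8]$ in place of $\mathcal V$, and $n\cdot\omega$ in place of $\eta_n(z)$.*

*Proof.* Rescale $\mathcal V$ to the unit square, and apply Lemma 2.2 with $\kappa=C/R$. The set $S_1$ contributes at most $h^C/R$.

Given $n$, choose $j$ with $|n_j|=|n|$, and fix all variables except $(\omega_j,k_j)$. Each piece of the graph of $\eta_n$ then lies in a plane allowed by Lemma 2.2. By Fubini, $S_2$ contributes at most $\exp(-ch^\tau)$ for each piece. There are at most $\exp(Ch^{3\tau/4})$ pieces in all.

For the last statement, use lines in place of planes. $\square$

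### 2.8 Proof of the Main Lemma

Write $h=h_i$ and $\mu=e^{-h^\tau}$. All norms have index $\gamma_i$. In Steps 1–3, the operator is $T(\xi;z,V(z))$. Call $\xi$ *singular at $z$* if $|\theta|\le3$ and no $2h$-column has defect at most $1/4$.

**Step 1. An algebraic description.** We construct a set
$$X\subset Q\times[-4,4]\times[0,4\pi]$$
of degree at most $h^C$, with two properties:

- (X1) if $(z,\xi)\in X$, then $\xi$ is not $h$-regular at $z$;
- (X2) at the other points of this box, some $2h$-column has defect at most $1/8$.

Restrict $V$ to $\Lambda_{h^2}$. Replace $V(z)$, and the functions $\cos(\phi+m\cdot k)$ for $|m|\le h$, by their Taylor polynomials of degree $\lfloor h^2\rfloor$. For $V$ we expand about the centre of $Q$. We obtain a polynomial matrix $\tilde T$, with columns in $\Lambda_h$ and rows in $\Lambda_{2h^2}$. Since $V$ is bounded on $\tilde Q$ in the stronger norm $\gamma_{i-1}$, we have $\|(T-\tilde T)w\|\le e^{-4h}\|w\|$ for $w$ supported in $\Lambda_h$.

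Let $|f|_2^2=\sum_nf(n)^2e^{2\gamma_i|n|}$, and set
$$\mathcal J(z,\xi)=\min_{w\in\mathbb R^{\Lambda_h}}\big(e^{-2h}|w|_2^2+h^{4b}|\tilde Tw-\delta_0|_2^2\big),\qquad X=\{\mathcal J>3\}.$$
By Cramer's rule, $\mathcal J$ is rational, of degree at most $h^C$. The inequalities $|f|_2\le\|f\|\le(\#\operatorname{supp}f)^{1/2}|f|_2$ give (X1) and (X2).

By (X1) and Property LD with $\nu=0$,
$$\operatorname{meas}\{\theta:(z,\theta,\phi)\in X\}\le\mu\qquad(z\in Q,\ \phi\in\mathbb F_{i-1}).\tag{2.9}$$

**Step 2. The sparseness condition.** Say that $z$ is *sparse* if the following holds. For every $s\in\Sigma_{i+1}$ and every $\xi\in\mathbb R\times\mathbb F_i$, there is $M\in\{s^{1/D},s/2\}$ with
$$\operatorname{diam}\{n\in\Lambda_M:\xi+nz\text{ is singular at }z\}\le M^{1/(8b)}.\tag{2.10}$$

Fix $s$, and put
$$M'=s^{1/D},\qquad R'=(M')^{1/(8b)},\qquad R''=\tfrac12(s/2)^{1/(8b)}.$$
Suppose that $k\in\mathbb K_N^b$, and that (2.10) fails for both values of $M$. After translating $\xi$ to one of the singular sites, we find three singular phases
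$$\xi,\quad\xi+nz,\quad\xi+n'z,\qquad R'<|n|\le2M',\quad R''<|n'|\le s,\tag{2.11}$$
with $\xi\in\mathbb R\times\mathbb F_i$.

**Step 3. Most parameters are sparse.**

*Discrete stages.* Fix $k\in\mathbb K_N^b$ and $\phi,\phi'\in\mathbb K_N\cap[0,2\pi)$. Let
$$S=\{(\omega,\eta):(\theta,\phi)\text{ and }(\theta+\eta,\phi')\text{ lie in }X_{(\omega,k)}\text{ for some }\theta\}.$$
Each set in (2.9) is a union of at most $h^C$ intervals. So the sections of $S$ have measure at most $h^C\mu$.

If (2.11) holds, then $n\cdot\omega\in S_\omega$ for some pair $\phi,\phi'$. By Lemma 2.3, these parameters have $\mathfrak m$-measure at most $N^2h^C/R'$. Here $N\le\exp(h^{\tau/4})$.

*Continuous stages.* Now (2.9) holds for all $\phi$, so $X_z$ has area at most $4\pi\mu$. Let
$$Z_z=\{(\eta,\eta')\in\mathcal V^2:\xi,\ \xi+\eta,\ \xi+\eta'\in X_z\text{ for some }\xi\}.$$
By (P1), $Z_z$ is covered by $(h^C/\mu)^3$ four-dimensional cubes of side $2\mu$. So its measure is at most $h^C\mu$.

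Let $S^1_z$ be the set of $\eta$ for which the section $Z_z(\eta)$ contains an axis-parallel square of side $\mu^{1/4}$. By Fubini, $S^1_z$ has area at most $h^C\mu^{1/2}$. For $\eta\notin S^1_z$, (P2) shows that $Z_z(\eta)$ has area at most $h^C\mu^{1/4}$. All these sets have degree at most $h^C$, jointly in $z$ and the other variables.

Apply Lemma 2.3 first to $S^1$, with $R=R'$. Then, for each $|n|\le2M'$ and each affine piece of $\eta_n$, apply it with $R=R''$ to the set
$$\{(z,\eta'):\eta_n(z)\notin S^1_z,\ \eta'\in Z_z(\eta_n(z))\}.$$
Let $\mathcal Y$ be the set of $z\in Q$ such that $(\eta_n(z),\eta_{n'}(z))\in Z_z$ for some $n,n'$ in the ranges (2.11). Since $(M')^{b+1}\le s^{1/(16b)}$, its Lebesgue measure is at most
$$h^C\Big(\frac1{R'}+\frac{(M')^{b+1}}{R''}\Big)\le\frac{h^C}{R'}.$$

If $N=\infty$, (2.11) and (X2) give $z\in\mathcal Y$.

If $N<\infty$, let (2.11) hold at $z=(\omega,k)$, and let $z'=(\omega,k')\in Q$ with $|k'-k|<\pi/N$. In passing from $z$ to $z'$, the three phases and $V$ move by at most
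$$C(s+\rho_{i-1}^{-1})/N\le e^{-5h},$$
because $N\ge e^{h^2}$. By (C1), none of the three new phases has a $2h$-column with defect at most $1/8$. By (X2), $z'\in\mathcal Y$. These $k'$ fill a set of measure at least $(\pi/N)^b$, and distinct grid points $k$ give disjoint sets. So the $\mathfrak m$-measure of the parameters satisfying (2.11) is again at most $h^C/R'$.

At both kinds of stages, $R'\ge h_{i+1}^{1/(8bD)}$. Summing over the three values of $s$, we obtain a Borel set $\mathcal Z$ of the stated measure, outside which every $z$ with $k\in\mathbb K_N^b$ is sparse.

**Step 4. Property LD.** Consider the family (2.7) for $(Q',V')$, with $\varrho=e^{-5h}$. Take $M$, and the set $\mathcal B$ of singular sites, from (2.10) at $z_*$ and $\xi=(\theta_0,\phi)$.

We have $|z(\theta_0+\zeta)-z_*|\le2\rho_i$. Fix $n\in\Lambda_M$. By Cauchy's estimate and (2.5), the phase, the parameter and the potential at the site $n$ differ from
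$$\big(\xi+nz_*+(\zeta,0),\ z_*,\ V(z_*)\big)$$
by at most
$$C(M+\rho_{i-1}^{-1})\rho_i+\exp(-h^{A^3})\le\exp(-3h^A).\tag{2.12}$$

If $n\notin\mathcal B$, take the trivial column when the first component of $\xi+nz_*$ exceeds $3$ in modulus. Otherwise take a $2h$-column with defect at most $1/4$ at $\xi+nz_*$. By (C1), (C2) and (2.12), condition (2.4) holds for all $|\zeta|\le\varrho$.

For $n\in\mathcal B$, note that $\phi+n\cdot k_*\in\mathbb F_{i-1}$. Use Property LD for $(Q,V)$, with $\nu=0$ and level $h^A$. Outside a set of real $\zeta$ of measure $Me^{-h^2}\ll\varrho$, all the phases $\xi+nz_*+(\zeta,0)$, $n\in\mathcal B$, are $h^A$-regular at $z_*$. Choose such a $\zeta_*$ with $|\zeta_*|\le\varrho/100$, and take the corresponding columns. By (C1) and (2.12), they satisfy (2.4) at $\zeta_*$.

Finally, $h^A\le\ell$ and $\|Y\|\le CM^2\exp(h^A)\le e^{2\ell}$. So Lemma A applies. $\square$

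## 3. Nonlinear analysis – proof of the Theorem

The function $\det\Gamma(k)$ is not identically zero. If $\alpha\neq0$, let all $k_j\to0$. If $\alpha=0$, the eigenvalues of $\Gamma$ are $3\beta(2b-1)$ and $-3\beta$.

We may therefore fix a finite union of closed cubes $\mathcal K\subset(0,2\pi)^b$, of relative volume at least $1-\sigma/2$, on which:

- $\det\Gamma\neq0$;
- the $\pm k_j$ are distinct modulo $2\pi$;
- $d(n\cdot\Omega(k),n\cdot k)\neq0$ for $n\in\Lambda_4\setminus\{0,\pm e_j\}$.

For $k\in\mathcal K$, the map $a\mapsto\omega$ in (1.3) is injective, with Jacobian at least $c\epsilon^{2b}$ in modulus. We identify $(k,a)$ with $z=(\omega,k)$. Then
$$\mathbb P\le C\epsilon^{-2b}\,\mathfrak m\quad\text{on }\{k\in\mathcal K\}.\tag{3.1}$$
Let $\mathcal G_0$ be the set of parameters such that $k\in\mathcal K$ satisfies Lemma 2.1. For small $\epsilon$, $\mathbb P(\mathcal G_0)\ge1-2\sigma/3$.

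### 3.1 The induction hypothesis

We construct Borel sets $\mathcal G_0\supset\mathcal G_1\supset\cdots$. Let $\mathcal Q_i$ be the family of half-open dyadic cubes of side $\rho_i$ that meet $\mathcal G_i$. Write $\mathcal E(L)$ for the sequences in $\mathcal E$ supported in $\Lambda_L$.

For each $Q\in\mathcal Q_i$ we construct a holomorphic map $v_i:\tilde Q\to\mathcal E(2L_i')$, real for real $z$. Let $V_i=g'(r_i)$ be the corresponding potential. The hypotheses at stage $i$ are as follows.

**(Hi)** On $\tilde Q$,
$$\|F(v_i)\|_{\gamma_{i+1}}\le\exp(-2h_{i+1}^{A^3}).$$
If $i\ge1$, then also $\|v_i-v_{i-1}\|_{\gamma_i}\le\exp(-h_i^{A^3})$.

**(Hii)** $(Q,V_i)$ is a stage $i$ pair with Property LD.

**(Hiii)** Let $i\ge1$, $z\in\mathcal G_i$, $L_{i-1}<|n|\le L_i$ and $|n\cdot\omega|\le3$. Then $nz$ is $s$-regular at $z$ for the stage $i-1$ pair. Here $s=h_i^A$ if $|n|\le L_i'$, and $s=h_i^{A^2}$ otherwise.

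**(Hiv)** $\mathbb P(\mathcal G_{i-1}\setminus\mathcal G_i)\le2/h_i$ for $i\ge1$.

*Remark.* The sites with $L_i'<|n|\le L_i$ are not used to construct $v_i$. They are treated one stage early, because the lines they determine are not steep enough on cubes of side $\rho_i$.

### 3.2 Solving a truncated equation

**Lemma 3.1.** *Let $Q$ have side at most $1/L$. Let $v\in\mathcal E(2L)$ and a linear map $W:\mathcal E(L)\to\mathcal E(2L)$ be holomorphic on $\tilde Q$, and real for real $z$. Assume that, in the norm $\gamma$ and the associated operator norm,*
$$\|v\|\le C,\qquad\|F(v)\|\le\mu,\qquad\|W\|\le K,\qquad\|F'(v)W-I\|\le\tfrac12.$$
*Assume also that $K\mu\le\epsilon$ and that $\epsilon K^2\mu$ is sufficiently small. Then there is a holomorphic $v'\in\mathcal E(2L)$, real for real $z$, with*
$$\|v'-v\|_\gamma\le4K\mu,\qquad\|F(v')\|_{\gamma'}\le8\mu e^{-(\gamma-\gamma')L}\quad(\gamma'<\gamma).$$

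*Proof.* The numbers $\Omega(n\cdot k)^2$, $|n|\le2L$, are bounded on $\tilde Q$. Hence $\|F'(v+w)-F'(v)\|\le C\epsilon\|w\|$ for $w\in\mathcal E(2L)$ of norm at most $1$.

Let $\Pi$ be restriction to $\Lambda_L$. On the ball $\|y\|\le4\mu$ of $\mathcal E(L)$, the map
$$y\mapsto y-\Pi F(v+Wy)$$
has derivative of norm at most $3/4$. It sends $0$ to a point of norm at most $\mu$. So it has a fixed point $y$, which is holomorphic in $z$ and real for real $z$.

Set $v'=v+Wy$. Then $F(v')$ vanishes on $\Lambda_L$, and $\|F(v')\|_\gamma\le8\mu$. $\square$

### 3.3 The initial step

Let $Q\in\mathcal Q_0$, and write $E_n=\delta_n+\delta_{-n}$. Since $\rho_0\ll\epsilon^2$, equation (1.3) defines $a=a(z)$ holomorphically on $\tilde Q$, with values close to $[1,2]^b$.

For $z\in\tilde Q$ and a free vector $a'$ near $a$, set
$$\bar v=\sum_{m=0}^3\epsilon^mv^{(m)},\qquad v^{(0)}=\sum_j\frac{a_j'}{\Omega(k_j)^2}E_{e_j}.$$
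For $m\ge1$, the sequence $v^{(m)}$ vanishes at $0$ and at the $\pm e_j$. At the other sites, $d(nz)v^{(m)}(n)$ is the coefficient of $\epsilon^m$ in $g(r)(n)$, with $z$ held fixed.

By induction, this coefficient is supported on sums of $m+1$ of the vectors $\pm e_j$. So only sites in $\Lambda_4$ occur, and there $|d(nz)|\ge c$. By parity, the coefficients of $\epsilon$ and $\epsilon^3$ vanish at $\pm e_j$.

Put $G(n)=\Omega(n\cdot k)^2/d(nz)$. The coefficient of $\epsilon^2$ at $e_j$ is
$$a_j'\Big[\big(3\beta+2\alpha^2G(2e_j)\big)a_j'^2+\sum_{l\neq j}\big(6\beta+4\alpha^2(G(e_j+e_l)+G(e_j-e_l))\big)a_l'^2\Big].$$
At $\omega=\Omega(k)$, with $p_\pm=\cos^2\frac{k_j\pm k_l}4$, the addition formulas give
$$G(2e_j)=\cot^2\tfrac{k_j}2,\qquad G(e_j\pm e_l)=\frac{p_\pm}{p_\mp-p_\pm}.$$
The last two values sum to $-1$, so we recover the matrix (1.2). Since $\omega=\Omega(k)+O(\epsilon^2)$, equation (1.3) yields, in the norm $\gamma_0=2$,
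$$F(\bar v)=\epsilon^2\sum_{j,l}a_j'\,\Gamma_{jl}\,(a_l^2-a_l'^2)\,E_{e_j}+O(\epsilon^4).\tag{3.2}$$

Differentiate (3.2) in $a'$, using Cauchy's estimate for the remainder, and then set $a'=a$. We get
$$F(\bar v)=O(\epsilon^4),\qquad F'(\bar v)\,\partial_{a_l'}\bar v=-2\epsilon^2\sum_ja_j\Gamma_{jl}a_lE_{e_j}+O(\epsilon^4).$$
Since $\Gamma$ is invertible, there are linear combinations $W_0E_{e_j}$ of the $\partial_{a_l'}\bar v$, of norm $O(\epsilon^{-2})$, such that
$$F'(\bar v)W_0E_{e_j}=E_{e_j}+O(\epsilon^2).$$
For the other nonzero $n\in\Lambda_{L_0}$, put $W_0E_n=E_n/d(nz)$. By Lemma 2.1(a), $|d(nz)|\ge\frac12\epsilon^{1/10}$ on $\tilde Q$.

In a weighted $\ell^1$ norm, operator norms are computed on the basis $E_n$. Hence, for $1\le\gamma\le2$,
$$\|W_0\|\le C\epsilon^{-2},\qquad\|F'(v)W_0-I\|\le C\epsilon^{1/2}.\tag{3.3}$$
The second bound holds whenever $\|v-\bar v\|_\gamma\le\epsilon^{3/2}$ and $\Omega(n\cdot k)^2$ is bounded on the support of $v$.

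Apply Lemma 3.1 with $L=L_0$, $K=C\epsilon^{-2}$ and $\mu=C\epsilon^4$. It gives $v_0$ with
$$\|v_0-\bar v\|_{\gamma_0}\le C\epsilon^2,\qquad\|F(v_0)\|_{\gamma_1}\le e^{-L_0/2}.\tag{3.4}$$
This proves (Hi), because $h_1^{A^3}\le L_0^{1/10}$.

We have $V_0=2\alpha\epsilon\sum_ja_jE_{e_j}+O(\epsilon^2)$. So Lemma B gives (Hii).

### 3.4 The new set of good parameters

Let $i\ge1$, assume the hypotheses up to stage $i-1$, and write $h=h_i$. We remove two sets from $\mathcal G_{i-1}$.

First, for each $Q\in\mathcal Q_{i-1}$, remove the set $\mathcal Z$ of the Main Lemma. By (3.1) and (2.5), this costs probability at most
$$C\epsilon^{-2b}\rho_{i-1}^{-2b}\,h_{i+1}^{-1/(10bD)}\le1/h.$$

Second, remove the points at which (Hiii) fails. Fix $Q\in\mathcal Q_{i-1}$, a site $n$ with $|n|>L_{i-1}$, and $j$ with $|n_j|=|n|$. Fix $k\in\mathbb K_N^b$, and the $\omega_l$ with $l\neq j$.

As $\omega_j$ varies, $z$ runs along a line. Parametrize it by $\theta=n\cdot\omega$. Its slope is $1/|n|\le1/L_{i-1}$, and $\phi=n\cdot k\in\mathbb F_{i-1}$ is constant along it. By (2.6), the phase $nz$ is $s$-regular, or has $|\theta|>4$, for all $\omega_j$ outside a set of measure $e^{-s^\tau}$.

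Since $A\tau=2$, summing over $n$ and $Q$ gives probability at most
$$C\epsilon^{-2b}\rho_{i-1}^{-2b}\big[(L_i')^be^{-h^2}+L_i^b\exp(-h^{2A})\big]\le1/h.$$
Call the remaining set $\mathcal G_i$. It satisfies (Hiii) and (Hiv).

### 3.5 Construction of $v_i$

Let $Q\in\mathcal Q_i$, and fix $z_*\in Q\cap\mathcal G_i$. We extend $W_0$ to a map $W$ on $\mathcal E(L_i')$.

Let $L_0<|n|\le L_i'$. If $|n\cdot\omega_*|>3$, let $w$ be the trivial column at $nz_*$. By (C2), its defect for $T(nz;z,V_{i-1}(z))$ is at most $1/4$ on $\tilde Q$.

Otherwise $L_{l-1}<|n|\le L_l$ for some $1\le l\le i$. Then (Hiii) at stage $l$ gives an $s$-column $w$ with
$$s\le\min(h_l^{A^2},h_i^A).$$
Its defect for $T(nz_*;z_*,V_{l-1}(z_*))$ is at most $s^{-2b}$, in the norm $\gamma_l\ge\gamma_i$. For $z\in\tilde Q$, Cauchy's estimate and (Hi) give
$$|nz-nz_*|+|z-z_*|+\|V_{i-1}(z)-V_{l-1}(z_*)\|_{\gamma_i}\le C(L_i'+\rho_{i-1}^{-1})\rho_i+\exp(-h_l^{A^3})\le e^{-3s}.$$
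By (C1), the defect of $w$ for $T(nz;z,V_{i-1}(z))$ is again at most $1/4$.

Define $WE_n$ to be $w(\cdot-n)$ plus its reflection, with the entry at $0$ deleted. The deletion has no effect, since $T(0)\delta_0=0$. The operator $T(0)$ commutes with reflection. Together with (3.3), this gives, in the norm $\gamma_i$,
$$\|W\|\le\exp(h^A),\qquad\|F'(v_{i-1})W-I\|\le\tfrac12.$$

Apply Lemma 3.1 with $L=L_i'$ and $\mu=\exp(-2h^{A^3})$. We obtain $v_i$ with
$$\|v_i-v_{i-1}\|_{\gamma_i}\le\exp(-h^{A^3}),\qquad\|F(v_i)\|_{\gamma_{i+1}}\le\exp(-2^{-i-1}e^h).$$
By (2.5), this proves (Hi). Moreover,
$$\|V_i-V_{i-1}\|_{\gamma_i}\le C\epsilon\exp(-h^{A^3}),$$
and $z_*$ lies outside $\mathcal Z$. So the Main Lemma gives (Hii). The induction is complete.

### 3.6 Proof of the Theorem

Let $\mathcal G$ be $\bigcap_i\mathcal G_i$, with the null set removed on which the rational independence statements fail. By (Hiv),
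$$\mathbb P(\mathcal G)\ge1-\frac{2\sigma}3-\sum_{i\ge1}\frac2{h_i}\ge1-\sigma.$$
The numbers $h_i$ depend on $N$, but in all cases $h_1\ge\epsilon^{-c_0/A^6}$. So every smallness condition above is met for $\epsilon<\epsilon_0(b,\sigma,\mathcal U)$.

For $z\in\mathcal G$, (Hi) shows that $v_i(z)$ converges, in the norm $\gamma=1$, to a real even sequence $v$ with $F(v)=0$. By (3.4),
$$\|v-v^{(0)}\|_1\le C\epsilon.$$
Define $U$ by (2.2). Then (A) solves (1.1). The term $v^{(0)}$ produces the first sum in (1.4), and $v-v^{(0)}$ produces the second. $\square$
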